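\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\newcommand\reals{\mathbb{R}}
\newcommand\complexes{\mathbb{C}}
\newcommand\norm[1]{\left\lVert#1\right\rVert}
\newcommand\ev[2]{\left\langle#1,#2\right\rangle}
\newcommand\DD{\mathcal{D}}
\newcommand\VV{\mathcal{V}}
\newcommand\QQ{\mathcal{Q}}
\newcommand\loc{\operatorname{loc}}

\numberwithin{equation}{section}

\begin{document}

\title{On the order of fundamental solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{\emph{Primary.} 35E05. \emph{Secondary.} 35E20, 42B10, 46F10.}
\keywords{The Malgrange--Ehrenpreis theorem; order of a distribution; structure theorems; sublevel sets of polynomials}

\begin{abstract}
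We determine the optimal order of the fundamental solution in the Malgrange--Ehrenpreis theorem in every dimension $n\geq 3$, on the integer scale as well as on the H\"older scale. In particular, for $n\geq4$, every non-zero constant coefficient operator on $\reals^n$ has a fundamental solution of order at most $\lfloor n/2\rfloor-1$, and this number cannot be lowered. The same estimates give the sharp exponent for the local $L^p$-Sobolev regularity, $1<p\leq 2$, when $n\geq 4$ and the operator involves all variables.
\end{abstract}

\maketitle

\section{Introduction}

By the theorem of Malgrange \cite{Malgrange} and Ehrenpreis \cite{Ehrenpreis}, each non-zero constant coefficient operator $P(D)$ on $\reals^n$ has a fundamental solution, that is, a distribution $E$ with $P(D)E=\delta$. Many constructions are now available \cite{H1,Konig,O-W}, and it is natural to ask how singular $E$ has to be. H\"ormander \cite{H57} showed that $E$ can be chosen with $\widehat{\phi E}=O(1/\widetilde P)$ for all $\phi\in\DD(\reals^n)$, where $\widetilde P^2=\sum_\alpha|P^{(\alpha)}|^2$; see also \cite[Section 10.2]{H2}. Such an $E$ belongs to $H^{-s}_{\loc}$ for $s>n/2$, so that its order is at most $\lfloor n/2\rfloor+1$, whatever the degree of $P$. The order, however, is an $L^1$-type notion, and the size of $\widehat{\phi E}$ does not determine it. The closest work in this direction is \cite{H99}, where H\"ormander, prompted by a remark of M.~Riesz, proved that fundamental solutions of hypoelliptic operators are locally integrable if $n=2$ but need not be so if $n\geq14$. To our knowledge, the least order that suffices for all operators on $\reals^n$ has not been determined.

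We solve this problem here for all $n\geq3$. Fractional orders will be allowed. Given a real number $s\geq0$, we say that $E\in\DD'(\reals^n)$ has \emph{order at most $s$} if for each compact set $K$ there is $C_K>0$ such that
$$
|\ev{E}{\varphi}|\leq C_K\norm{\varphi}_{C^s},\qquad \varphi\in\DD(\reals^n),\ \operatorname{supp}\varphi\subseteq K,
$$
where $\norm{\cdot}_{C^s}$ is the usual $C^s$-norm if $s$ is an integer and the H\"older norm otherwise.

\begin{theorem}\label{t:main}
Let $n\geq3$ and set
$$
s_n=\max\left\{\frac{n-3}{4},\frac{n-4}{2}\right\}.
$$
\begin{enumerate}
\item Every non-zero constant coefficient operator on $\reals^n$ has a fundamental solution that has order at most $s$ for all $s>s_n$.
\item There is a second order operator on $\reals^n$ none of whose fundamental solutions has order at most $s_n$.
\end{enumerate}
\end{theorem}

The extremal operator is the Schr\"odinger operator if $n=3,4$, and the ultrahyperbolic operator of signature $(2,n-2)$ if $n\geq5$. For $n\geq 5$, the classical threshold $n/2$ is thus too large by exactly two derivatives. On the integer scale, we obtain a sharp structure theorem.

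\begin{corollary}\label{c:structure}
Let $n\geq3$ and $k_n=\max\{1,\lfloor n/2\rfloor-1\}$. Every non-zero constant coefficient operator on $\reals^n$ has a fundamental solution of the form
$$
E=\sum_{|\alpha|\leq k_n}f_\alpha^{(\alpha)},\qquad f_\alpha\in L^1_{\loc}(\reals^n).
$$
This is false with $k_n-1$ in place of $k_n$, even if the $f_\alpha$ are allowed to be Radon measures.
\end{corollary}

The singularities of the classical fundamental solutions of the two extremal operators are well known \cite{G-S,O-W}. The substance of Theorem \ref{t:main} is that no operator behaves worse, however degenerate its characteristic variety may be. Stationary phase is not available in this generality. Instead, we cut H\"ormander's fundamental solution into pieces on which $\widetilde P(\xi)$ and $|\xi|$ have a fixed dyadic size, and bound the $L^1$-norm of each piece by weighted $L^2$-norms, in the manner of the Carlson--Beurling inequality \cite[Chapter 1]{B-T-W}. This leads to estimating the measure of the sublevel sets of $\widetilde P$ and of their projections. The decisive step is algebraic (Proposition \ref{p:trichotomy}): either the derivatives of $P$ force these sets to be small, or $P$ is built from one non-singular quadratic form, linear terms, and polynomials in one further variable. In the latter case, the pieces concentrate near a cone, which supplies the missing gain.

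Our estimates also settle the corresponding question for Sobolev regularity, apart from the critical exponent itself. Theorem \ref{t:sobolev} gives the sharp exponent in the scale $H^{-s,p}_{\loc}$, for $1<p\leq2$ and $n\geq4$, for operators that involve all variables. For $p=2$ it equals $(n-3)/2$.

Section \ref{s:prelim} recalls H\"ormander's construction and records a sublevel set estimate for quadratic polynomials. Section \ref{s:symbols} contains the $L^1$-estimates for the pieces, and Section \ref{s:structure} the algebraic step. We prove Theorem \ref{t:main} and Corollary \ref{c:structure} in Section \ref{s:order}, and discuss Sobolev regularity in Section \ref{s:sobolev}.

\section{Preliminaries}\label{s:prelim}

We write $D=-i\partial$ and $\widehat\varphi(\xi)=\int\varphi(x)e^{-ix\cdot\xi}dx$, and denote the inverse Fourier transform of $a$ by $\check a$. The $L^p$-norm is denoted by $\norm{\cdot}_p$ and the Lebesgue measure of a set $A$ by $|A|$. On a zero-dimensional space, the Lebesgue measure is the unit mass.

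\subsection{H\"ormander's fundamental solution}\label{ss:Hormander}
Let $m\geq1$. We identify a complex polynomial $Q$ on $\reals^n$ of degree at most $m$ with the vector in $\reals^M$ formed by the real and imaginary parts of $Q^{(\alpha)}(0)$, $|\alpha|\leq m$. Its Euclidean norm is $\widetilde Q(0)$. Let $Z$ be the closed unit ball in $\complexes^n$ and $d\lambda$ the Lebesgue measure on $\complexes^n$. By \cite[Section 7.3, proof of Theorem 7.3.10]{H1}, there is $\Phi\in C^\infty((\reals^M\setminus\{0\})\times\complexes^n)$ such that:
\begin{enumerate}
\item $\Phi(Q,\zeta)$ is homogeneous of degree $0$ in $Q$ and vanishes for $\zeta\notin Z$;
\item $\int f(\zeta)\Phi(Q,\zeta)d\lambda(\zeta)=f(0)$ for all entire functions $f$;
\item $\widetilde Q(0)\leq C|Q(\zeta)|$ on the support of $\Phi$.
\end{enumerate}
Hence, $F(Q,\zeta)=\Phi(Q,\zeta)/Q(\zeta)$, defined as $0$ off the support of $\Phi$, is smooth and positively homogeneous of degree $-1$ in $Q$.

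Let $P$ have degree $m$ and let $v(\xi)\in\reals^M$ be the vector corresponding to $P(\xi+\cdot)$. Its components are the real and imaginary parts of the $P^{(\alpha)}(\xi)$, and $|v|=\widetilde P$. After multiplying $P$ by a constant, we assume that $|v|\geq1$ on $\reals^n$. Put $m_\zeta(\xi)=F(v(\xi),\zeta)$. By property (2), the formula
\begin{equation}\label{eq:E}
\begin{split}
\ev{E}{\varphi}&=(2\pi)^{-n}\int_Z\int_{\reals^n}\widehat\varphi(-\xi-\zeta)m_\zeta(\xi)\,d\xi\,d\lambda(\zeta)\\
&=\int_Z\ev{\check m_\zeta}{e^{ix\cdot\zeta}\varphi}d\lambda(\zeta)
\end{split}
\end{equation}
defines a fundamental solution of $P(D)$.

Fix $\beta\in\DD(\reals)$ with $\beta=1$ on $[-1,1]$ and $\operatorname{supp}\beta\subseteq[-2,2]$. The functions $\chi_1(\xi)=\beta(|\xi|)$ and $\chi_R(\xi)=\beta(|\xi|/R)-\beta(2|\xi|/R)$, $R=2,4,8,\ldots$, form a partition of unity on $\reals^n$. Set $\psi_\zeta(y)=F(y,\zeta)(\beta(|y|)-\beta(2|y|))$. These functions are supported in $\{1/2\leq|y|\leq2\}$ and form a bounded subset of $\DD(\reals^M)$ as $\zeta$ runs through $Z$. By homogeneity,
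\begin{equation}\label{eq:decomposition}
m_\zeta(\xi)\chi_R(\xi)=\sum_{T=1,2,4,\ldots}\frac1T\,\psi_\zeta\left(\frac{v(\xi)}{T}\right)\chi_R(\xi),
\end{equation}
and only terms with $T\leq CR^m$ can be non-zero.

\subsection{Sublevel sets of quadratic polynomials}
The next lemma is proved by the standard Fourier argument for concentration functions (cf.\ \cite{Esseen}). Its uniformity in the lower order terms will be important.

\begin{lemma}\label{l:quadrics}
Let $q_1,\ldots,q_k$ be real quadratic forms on $\reals^d$ such that every non-trivial linear combination of them has rank at least $r$, and let $0<\nu\leq\min\{k,r/2\}$. There is $C>0$ such that, for all $\tau\geq1$, all balls $B$ of radius $\varrho\geq1$, and all real affine functions $\ell_1,\ldots,\ell_k$,
$$
|\{\xi\in B:\ |q_j(\xi)+\ell_j(\xi)|\leq\tau,\ j=1,\ldots,k\}|\leq C\,\tau^\nu\varrho^{d-2\nu}\log(2\varrho).
$$
\end{lemma}

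\begin{proof}
We may suppose that $\varepsilon=\tau/\varrho^2\leq1$. Write $g=(q_j+\ell_j)_{j}$. After a translation and a dilation, which only change the $\ell_j$, we have to show that
$$
A=\{\xi: |\xi|\leq1,\ g(\xi)\in[-\varepsilon,\varepsilon]^k\}
$$
has measure $O(\varepsilon^\nu\log(2/\varepsilon))$. Choose a Schwartz function $\phi\geq0$ on $\reals^k$ such that $\phi\geq1$ on $[-1,1]^k$ and $\widehat\phi$ has compact support. Fourier inversion gives
$$
|A|\leq C\int_{\reals^d}\phi(g(\xi)/\varepsilon)e^{-|\xi|^2}d\xi\leq C'\varepsilon^k\int_{|w|\leq C'/\varepsilon}\left|\int_{\reals^d}e^{iw\cdot g(\xi)-|\xi|^2}d\xi\right|dw .
$$
By compactness, $\sum_j w_jq_j$ has at least $r$ eigenvalues of modulus at least $c|w|$, for some $c>0$. Since
$$
\left|\int_\reals e^{-(1-i\mu)u^2+ibu}du\right|\leq\sqrt\pi(1+\mu^2)^{-1/4},\qquad \mu,b\in\reals,
$$
an orthogonal diagonalization shows that the inner integral is $O((1+|w|)^{-\nu})$, uniformly in the $\ell_j$. It remains to integrate with respect to $w$.
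\end{proof}

\section{The sublevel sets of $\widetilde P$}\label{s:symbols}

Following \cite{H55}, a polynomial $P$ on $\reals^n$ is called \emph{complete} if $\partial_eP\neq0$ for all $e\in\reals^n\setminus\{0\}$. In this section and the next one, we fix a complete polynomial $P$ on $\reals^n$, $n\geq1$. Let $\VV$ be the real linear span of the components of $v$. This space contains the constants and is closed under differentiation.

For $T,R\geq1$ we set
$$
S=S_{T,R}=\{\xi\in\reals^n:\ |v(\xi)|\leq2T,\ |\xi|\leq2R\}
$$
and
$$
\rho=\min\{T,R\},\qquad\Lambda=\max\{T,R\}.
$$
A \emph{symbol} is a function of the form
$$
a(\xi)=\Psi(v(\xi)/T,\xi/R),
$$
where $\Psi$ ranges over a bounded subset of $\DD(\reals^M\times\reals^n)$ and is supported in the product of the closed balls of radius $2$ about the origin. The terms in \eqref{eq:decomposition} are symbols divided by $T$.

We write $X\lesssim Y$ if $X\leq CY$, and $X\lessapprox Y$ if $X\leq C(1+\log\Lambda)^CY$. Here $C$ may depend on $P$, on the bounded set containing $\Psi$, and on objects chosen in terms of $P$ alone, such as linear coordinates, subspaces, and elements of $\VV$. It never depends on $T$ or $R$.

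On $S$, each element of $\VV$ is $O(T)$, each affine function is $O(R)$, and each affine element of $\VV$ is therefore $O(\rho)$. Symbols are $O(1)$ and supported in $S$. Moreover, $\partial_jv=A_jv$ for constant matrices $A_j$, so the chain rule shows that \emph{all derivatives of a symbol are again symbols}. The Cauchy--Schwarz inequality and Plancherel's theorem then yield
\begin{equation}\label{eq:basic}
\norm{\check a}_1^2\lesssim\sum_{|\alpha|\leq n}\norm{\partial^\alpha a}_2^2\lesssim|S|.
\end{equation}
We need two refinements of this inequality.

\subsection{Estimates via projections}
For a subspace $K\subseteq\reals^n$, let $\pi_K:\reals^n\to\reals^n/K$ be the quotient mapping. By a line we mean a one-dimensional subspace.

\begin{lemma}\label{l:line}
Let $L$ be a line. Every symbol $a$ satisfies $\norm{\check a}_1^2\lessapprox|\pi_LS|$.
\end{lemma}

\begin{proof}
Choose coordinates $\xi=(\xi',\xi_n)$ such that $L$ is the $\xi_n$-axis. Let $b$ be a symbol, fix $\xi'$, and put $g=b(\xi',\cdot)$. We have $\norm{g}_1\lesssim R$, $\norm{g'}_\infty\lesssim1$, and
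$$
|g'|\lesssim\frac1T\sum_{j=1}^M|\partial_nv_j|\,\mathbf 1_{\{|v_j|\leq2T\}}+\frac1R\,\mathbf 1_{\{|\xi|\leq2R\}}.
$$
Each polynomial $v_j(\xi',\cdot)$ has at most $m$ intervals of monotonicity. On each of them, the integral of $|\partial_nv_j|\mathbf 1_{\{|v_j|\leq2T\}}$ is at most $4T$. Hence, $\norm{g'}_1\lesssim1$. It follows that $\norm{g'}_2\lesssim1$ and $|\check g(x_n)|\lesssim(|x_n|+1/R)^{-1}$. The weight $w(x_n)=(|x_n|+1/R)(1+|x_n|)$ thus satisfies
$$
\int_\reals\frac{dx_n}{w(x_n)}\lessapprox1,\qquad
\int_\reals w|\check g|^2\,dx_n\lesssim\int_{-1}^1\frac{dx_n}{|x_n|+1/R}+\norm{g'}_2^2\lessapprox1 .
$$
Notice also that $g=0$ if $\xi'\notin\pi_LS$. We apply this to $b=\partial_{\xi'}^\alpha a$, $|\alpha|\leq n$. The Cauchy--Schwarz inequality and Plancherel's theorem in $x'$ give
$$
\norm{\check a}_1^2\lessapprox\sum_{|\alpha|\leq n}\int_{\reals^n}w(x_n)|(x')^\alpha\check a(x)|^2dx\lessapprox|\pi_LS|. \qedhere
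$$
\end{proof}

The following lemma is related to H\"ormander's result that $\widetilde P$ tends to infinity when $P$ is complete \cite{H55}.

\begin{lemma}\label{l:flag}
Every subspace $K\neq\{0\}$ of codimension $r$ contains a line $L$ such that
$$
|\pi_LS|\lesssim\rho^{n-1-r}|\pi_KS|\qquad\text{and}\qquad|S|\lesssim\rho^{n-r}|\pi_KS|.
$$
\end{lemma}

\begin{proof}
It suffices to find a hyperplane $K'$ of $K$ with $|\pi_{K'}S|\lesssim\rho|\pi_KS|$, and to iterate. By completeness, there is $g\in\VV$ such that the polynomial mapping $\xi\mapsto dg(\xi)|_K$, with values in the dual of $K$, is not identically zero. Replacing $g$ by a suitable derivative, we may assume that this mapping is a non-zero constant $\ell$. Thus,
$$
g(\xi+e)=g(\xi)+\ell(e),\qquad \xi\in\reals^n,\ e\in K.
$$
Let $K'=\ker\ell$. If $\xi$ and $\xi+e$ belong to $S$ and $e\in K$, then $|\ell(e)|\lesssim T$ and $|\ell(e)|\lesssim R$. Each fibre of $\reals^n/K'\to\reals^n/K$ therefore meets $\pi_{K'}S$ in a set of diameter $O(\rho)$, and the claim follows from Fubini's theorem.
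\end{proof}

Taking $K=\reals^n$ and using Lemma \ref{l:line}, we obtain
\begin{equation}\label{eq:crude}
\norm{\check a}_1^2\lessapprox\rho^{n-1},\qquad|S|\lesssim\rho^n .
\end{equation}

\subsection{Conical polynomials}
Let $n\geq4$. We call $P$ \emph{conical} if there are $d\in\{n-1,n\}$ and linear coordinates $\xi=(t,\eta)\in\reals^{n-d}\times\reals^d$ with the following properties:
\begin{enumerate}
\item[(C1)] $\VV$ contains a polynomial $g=q(\eta)+b(t)$, where $q$ is a non-singular quadratic form on $\reals^d$;
\item[(C2)] every element of $\VV$ is the sum of a constant multiple of $g$, a linear form in $\eta$, and a polynomial in $t$;
\item[(C3)] $|t|\lesssim\Lambda^{1/2}$ on $S$.
\end{enumerate}
If $d=n$, there is no variable $t$, and polynomials in $t$ are just constants.

\begin{lemma}\label{l:cone}
Let $P$ be conical. Then $|S|\lessapprox T\Lambda\rho^{n-3}$, and every symbol $a$ satisfies $\norm{\check a}_1^2\lessapprox T\Lambda\rho^{n-4}$.
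\end{lemma}

\begin{proof}
Put $\kappa=\Lambda^{(n-d)/2}$. We may assume that $q(\eta)=\sum_j\epsilon_j\eta_j^2$ with $\epsilon_j=\pm1$. Differentiating $g$, we see that $\eta_j\in\VV$, so that $|\eta|\lesssim\rho$ on $S$. We apply Lemma \ref{l:quadrics} with $k=\nu=1$ to $g(t,\cdot)$ and integrate in $t$ to find
\begin{equation}\label{eq:conevolume}
|S|\lessapprox\kappa T\rho^{d-2}.
\end{equation}
If $d=n-1$, then $b'\in\VV$ and $|b(t)|\lesssim(1+|t|)(1+|b'(t)|)$, because $b$ is a fixed polynomial in one variable. For both values of $d$, it follows that
$$
|q(\eta)|\leq|g|+|b|\lesssim\kappa T\qquad\text{on }S.
$$

Write $a=\Psi\circ Y$ with $Y(\xi)=(v(\xi)/T,\xi/R)$. By (C2), there is a fixed vector $c$ such that
$$
\partial_{\eta_j}Y=\frac{2\epsilon_j\eta_j}{T}\,c+O(1/\rho),\qquad\partial^2_{\eta_j}Y=\frac{2\epsilon_j}{T}\,c .
$$
Since $|\eta|\lesssim T$ on $S$, the chain rule gives
$$
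q(\partial_\eta)a=\frac{4q(\eta)}{T^2}\,(\partial_c^2\Psi)\circ Y+O(1/\rho)=O(\varepsilon),\qquad\varepsilon=\kappa/\rho .
$$
The same bound holds for the derivatives of $a$, as they are symbols. Let $y$ be the part of $x$ that is dual to $\eta$ and set $W(x)=(1+\varepsilon^{-2}q(y)^2)(1+|x|)^{2n}$. By Plancherel's theorem,
$$
\int_{\reals^n}W|\check a|^2dx\lesssim\sum_{|\alpha|\leq n}\left(\norm{\partial^\alpha a}_2^2+\varepsilon^{-2}\norm{q(\partial_\eta)\partial^\alpha a}_2^2\right)\lesssim|S|.
$$

Next, we estimate $\int W^{-1}$. As $\nabla q$ vanishes only at the origin, the set $\{1/2\leq|y|\leq1,\ |q(y)|\leq\tau\}$ has measure $O(\tau)$ for $\tau>0$. Rescaling and summing over dyadic shells, we obtain, since $d\geq3$,
$$
|\{x:\ |x|\leq2^j,\ |q(y)|\leq\tau\}|\lesssim2^{j(n-2)}\tau .
$$
Consequently,
$$
\int_{\reals^n}\frac{dx}{W(x)}\lesssim\sum_{j,k\geq0}2^{-2jn}2^{-2k}\,2^{j(n-2)}2^k\varepsilon\lesssim\varepsilon .
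$$
The Cauchy--Schwarz inequality and \eqref{eq:conevolume} now show that $\norm{\check a}_1^2\lesssim\varepsilon|S|\lessapprox\kappa^2T\rho^{d-3}$. Both assertions follow because $\kappa\geq1$ and $\kappa^2\rho^{d}\leq\Lambda\rho^{n-1}$.
\end{proof}

\section{The structure of complete polynomials}\label{s:structure}

We show in this section that the conical polynomials are the only ones for which measure estimates alone may be insufficient.

\begin{proposition}\label{p:trichotomy}
Let $n\geq4$. At least one of the following statements holds:
\begin{enumerate}
\item[(A)] There is a subspace $K\neq\{0\}$, of codimension $r$ say, such that $|\pi_KS|\lessapprox\Lambda\rho^{r-2}$.
\item[(B)] $|S|\lessapprox T\Lambda\rho^{n-4}$.
\item[(C)] $P$ is conical.
\end{enumerate}
\end{proposition}

\begin{proof}
We shall use the following fact twice: if all first order derivatives of a non-zero cubic form are multiples of one quadratic form $q$, then $q$ has rank one. Indeed, the derivatives along some hyperplane then vanish, so the cubic form is the cube of a linear form.

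\emph{Step 1: Elements of degree two.} Let $\QQ$ be the space of quadratic parts of the elements of $\VV$ of degree at most two. A complex affine function depends on at most two real linear forms, so that $\deg P\geq2$ and $\QQ\neq\{0\}$. If $q\in\QQ$, then $q$ differs from an element of $\VV$ by an affine function, and the linear forms $\partial_jq$ belong to $\VV$. Hence,
\begin{equation}\label{eq:q}
|q|\lesssim\Lambda\quad\text{and}\quad|\nabla q|\lesssim\rho\qquad\text{on }S.
\end{equation}

Suppose that some $q\in\QQ$ has rank $r$ with $2\leq r<n$, and let $K$ be its kernel. By \eqref{eq:q}, the set $\pi_KS$ lies in a ball of radius $O(\rho)$, and Lemma \ref{l:quadrics} with $k=\nu=1$ gives (A).

Suppose next that all non-zero forms in $\QQ$ are non-singular. Then $\VV$ contains all linear forms, whence $\QQ\subseteq\VV$ and $|\xi|\lesssim\rho$ on $S$. If $\dim\QQ\geq2$, Lemma \ref{l:quadrics} with $k=\nu=2$ yields $|S|\lessapprox T^2\rho^{n-4}$, which implies (B). If $\dim\QQ=1$, the above fact shows that $\VV$ has no element of degree three, and hence none of higher degree. Thus, (C) holds with $d=n$.

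In the remaining case, $\QQ$ contains a form of rank one. We choose coordinates $\xi=(t,\eta)\in\reals\times\reals^{n-1}$ such that $t^2\in\QQ$. By \eqref{eq:q},
\begin{equation}\label{eq:t}
|t|\lesssim\Lambda^{1/2}\qquad\text{on }S.
\end{equation}
Put $S_t=\{\eta:(t,\eta)\in S\}$ and let $\VV_j$ consist of the elements of $\VV$ of degree at most $j$ in $\eta$. Below, $\ell$ and $\ell_0$ denote linear forms in $\eta$, and $b$ denotes a polynomial in $t$.

\emph{Step 2: The space $\VV_1$.} Suppose that $\nabla_\eta g$ is non-constant for some $g\in\VV_1$. After differentiating with respect to $t$, we may assume that $g=t\ell(\eta)+\ell_0(\eta)+b(t)$ with $\ell\neq0$. On $S$, we have $|t\ell(\eta)+b(t)|\lesssim\Lambda$ and $|\ell(\eta)|\lesssim\Lambda$. The subspace $K=\{t=\ell=0\}$ has codimension two and satisfies
$$
|\pi_KS|\lesssim\int_{|t|\leq C\Lambda^{1/2}}\frac{\Lambda}{1+|t|}\,dt\lessapprox\Lambda ,
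$$
so that (A) holds. From now on, we may therefore assume that
\begin{equation}\label{eq:V1}
\text{every element of $\VV_1$ has the form }\ell(\eta)+b(t).
\end{equation}
Notice that $\VV\neq\VV_1$. Otherwise, \eqref{eq:V1} applied to the real and imaginary parts of $P$ would show that $P$ depends on at most three real linear forms, contrary to completeness.

\emph{Step 3: The space $\VV_2$.} Let $g\in\VV_2$. Applying \eqref{eq:V1} to the $\partial_{\eta_j}g$, we see that the Hessian of $g$ with respect to $\eta$ is constant. Hence, $\partial_tg\in\VV_1$, and \eqref{eq:V1} shows that $\nabla_\eta\partial_tg$ is constant as well. Thus,
\begin{equation}\label{eq:V2}
g=q(\eta)+t\ell(\eta)+\ell_0(\eta)+b(t)
\end{equation}
for a quadratic form $q$ on $\reals^{n-1}$. The forms $q$ arising in this way make up a vector space $\QQ'$, which is non-zero because $\VV\neq\VV_1$. Since $g$, $\nabla_\eta g$, and $\partial_tg$ are $O(T)$ on $S$, while linear forms are $O(R)$, we have, uniformly in $t$,
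\begin{equation}\label{eq:slices}
\begin{gathered}
|q(\eta)+t\ell(\eta)+b(t)|\lesssim\Lambda\qquad\text{for }\eta\in S_t,\\
\operatorname{diam}\nabla q(S_t)\lesssim\rho,\qquad\operatorname{diam}\ell(S_t)\lesssim\rho .
\end{gathered}
\end{equation}
We distinguish three cases.

\emph{Case 1: Some $q\in\QQ'$ has rank one.} Write $q=\pm\mu^2$ with $\mu$ linear, and take $g$ as in \eqref{eq:V2}. The subspace $K=\{t=\mu=\ell=0\}$ has codimension $r\in\{2,3\}$ and is therefore non-zero. If $r=3$, we fix the values of $t$ and $\ell$. If $r=2$, then $\ell$ is a multiple of $\mu$, and we fix only $t$. In both cases, the first inequality in \eqref{eq:slices} bounds a monic quadratic polynomial in $\mu$ by $O(\Lambda)$, which confines $\mu$ to a set of measure $O(\Lambda^{1/2})$. By \eqref{eq:t} and the last inequality in \eqref{eq:slices}, we obtain $|\pi_KS|\lesssim\Lambda\rho^{r-2}$, that is, (A).

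\emph{Case 2: Some $q\in\QQ'$ has rank $j$ with $2\leq j\leq n-2$.} Let $K=\{0\}\times\ker q$. This is a non-zero subspace of codimension $r=j+1$. By \eqref{eq:t} and \eqref{eq:slices}, the image of $S_t$ in $\reals^{n-1}/\ker q$ lies in a ball of radius $O(\rho)$, and $q(S_t)$ lies in an interval of length $O(\Lambda+\Lambda^{1/2}\rho)$. Lemma \ref{l:quadrics} with $k=\nu=1$, together with the trivial bound, shows that this image has measure
$$
\lessapprox\rho^{j-2}\min\{\rho^2,\Lambda+\Lambda^{1/2}\rho\}\leq2\Lambda^{1/2}\rho^{j-1}.
$$
Integration in $t$ gives $|\pi_KS|\lessapprox\Lambda\rho^{j-1}$, which is again (A).

\emph{Case 3: All non-zero forms in $\QQ'$ have rank $n-1$.} By \eqref{eq:slices}, the sets $S_t$ have diameter $O(\rho)$. Assume first that $\dim\QQ'\geq2$, and take two elements \eqref{eq:V2} whose forms $q$ are linearly independent. Both are $O(T)$ on $S$. As $n-1\geq3$, we may apply Lemma \ref{l:quadrics} with $k=2$ and $\nu=3/2$ for each fixed $t$. In view of \eqref{eq:t},
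$$
|S|\lessapprox\Lambda^{1/2}T^{3/2}\rho^{n-4}\leq T\Lambda\rho^{n-4},
$$
so that (B) holds.

Finally, assume that $\QQ'=\reals q$. If $\VV\neq\VV_2$, then $\VV$ has an element of degree exactly three in $\eta$. For a suitable value of $t$, its cubic part in $\eta$ is a non-zero form whose derivatives are multiples of $q$, which is impossible. Hence, $\VV=\reals g+\VV_1$ with $g$ as in \eqref{eq:V2}. Since $q$ is non-singular, a substitution $\eta\mapsto\eta+tw$, $w\in\reals^{n-1}$, removes the term $t\ell(\eta)$ from $g$; it preserves \eqref{eq:t} and \eqref{eq:V1}. Differentiating $g$, we then see that $\VV$ contains all linear forms in $\eta$, so we may also subtract $\ell_0$ from $g$. Conditions (C1)--(C3) now hold with $d=n-1$.
\end{proof}

\begin{corollary}\label{c:key}
Let $n\geq4$ and put $N=\min\{\rho^{n-1},T^2R\rho^{n-5}\}$. Every symbol $a$ satisfies
$$
\norm{\check a}_1^2\lessapprox N,\qquad\norm{\check a}_2^2\lessapprox\rho N .
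$$
\end{corollary}

\begin{proof}
We have $\norm{\check a}_2^2\lesssim|S|$ and $T^2R\rho^{n-5}=T\Lambda\rho^{n-4}$. In view of \eqref{eq:crude}, it suffices to show that $\norm{\check a}_1^2\lessapprox T\Lambda\rho^{n-4}$ and $|S|\lessapprox T\Lambda\rho^{n-3}$. In case (A), this follows from Lemmas \ref{l:line} and \ref{l:flag}, because $\rho\leq T$. In case (B), it follows from \eqref{eq:basic}. In case (C), it is Lemma \ref{l:cone}.
\end{proof}

\section{The order of fundamental solutions}\label{s:order}

\subsection{The upper bound}
For $n\geq4$ and $1\leq p\leq2$, we put
\begin{equation}\label{eq:snp}
s_n(p)=\max\left\{\frac{n-1}{4}-\frac1{2p},\ \frac{n-2}{2}-\frac1p\right\}.
\end{equation}
The maximum equals the first entry if $n=4$ and the second one if $n\geq5$. For $1\leq n\leq3$, we put $s_n(1)=0$. Thus, $s_n(1)=s_n$ for all $n\geq3$.

\begin{proposition}\label{p:dyadic}
Let $P$ be a complete polynomial on $\reals^n$. Let $1\leq p\leq2$ if $n\geq4$, and let $p=1$ if $n\leq3$. There is $C>0$ such that
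$$
\norm{(m_\zeta\chi_R)^\vee}_p\leq C(1+\log R)^CR^{s_n(p)},\qquad\zeta\in Z,\ R=1,2,4,\ldots
$$
\end{proposition}

\begin{proof}
The sum \eqref{eq:decomposition} has $O(1+\log R)$ non-zero terms, and $\Lambda\lesssim R^m$ for each of them. It is therefore enough to prove that $T^{-2}\norm{\check a}_p^2\lessapprox R^{2s_n(p)}$ for all symbols $a$. If $n\leq3$, this follows from \eqref{eq:crude}, as $\rho^{n-1}\leq T^2$.

Let $n\geq4$ and $\theta=1-1/p\in[0,1/2]$. H\"older's inequality and Corollary \ref{c:key} give
$$
T^{-2}\norm{\check a}_p^2\leq T^{-2}\norm{\check a}_1^{2(1-2\theta)}\norm{\check a}_2^{4\theta}\lessapprox\rho^{2\theta}\min\{\rho^{n-3},R\rho^{n-5}\}.
$$
If $n\geq5$, the right-hand side is at most $R^{n-4+2\theta}=R^{2s_n(p)}$. If $n=4$, it is at most
$$
\rho^{2\theta}\rho^{1/2-\theta}(R/\rho)^{1/2+\theta}=R^{1/2+\theta}=R^{2s_4(p)}. \qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}(1)]
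Suppose first that $P$ is complete, where now $n\geq1$ is arbitrary, and let $s>s_n(1)$. Choose an even function $\omega\in\DD(\reals^n\setminus\{0\})$ with $\omega(\xi)=1$ for $1/2\leq|\xi|\leq2$. All moments of $\check\omega$ vanish, so Taylor's formula gives $\norm{\omega(D/R)\varphi}_\infty\leq CR^{-s}\norm{\varphi}_{C^s}$. By Proposition \ref{p:dyadic}, we have, for all $\varphi\in\DD(\reals^n)$,
\begin{equation}\label{eq:sum}
\begin{split}
|\ev{\check m_\zeta}{\varphi}|&\leq\norm{(m_\zeta\chi_1)^\vee}_1\norm{\varphi}_\infty+\sum_{R=2,4,\ldots}\norm{(m_\zeta\chi_R)^\vee}_1\norm{\omega(D/R)\varphi}_\infty\\
&\leq C\norm{\varphi}_{C^s},
\end{split}
\end{equation}
uniformly for $\zeta\in Z$. Applying this to $e^{ix\cdot\zeta}\varphi$, we find that the fundamental solution \eqref{eq:E} has order at most $s$.

Now let $n\geq3$ and let $P\neq0$ be arbitrary. If $P$ is constant, we take $E=\delta/P$. Otherwise, after an orthogonal change of variables, $P$ is a complete polynomial in the first $n'$ variables, for some $1\leq n'\leq n$. Let $E'$ be its fundamental solution \eqref{eq:E} on $\reals^{n'}$. Since $s_{n'}(1)\leq s_n$, the distribution $E=E'\otimes\delta$ is as required.
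\end{proof}

\subsection{The two extremal operators}\label{ss:examples}
Any fundamental solution $E$ of $P(D)$ satisfies
\begin{equation}\label{eq:reproduce}
u(0)=\ev{E(x)}{(P(D)u)(-x)},\qquad u\in\DD(\reals^n).
\end{equation}
To prove Theorem \ref{t:main}(2), it thus suffices to find test functions $u$, supported in a fixed ball, for which $u(0)$ is unbounded while $\norm{P(D)u}_{C^{s_n}}$ remains bounded. We do so in the next two propositions. As in the classical counterexamples to $L^p$-estimates for the wave equation \cite{Littman}, we use solutions that focus at one point. Fix $\chi\in\DD(\reals^n)$ with $\chi(x)=1$ for $|x|\leq1$ and $\chi(x)=0$ for $|x|\geq2$.

\begin{proposition}\label{p:ultra}
Let $n\geq5$ and write $x=(y,z)\in\reals^2\times\reals^{n-2}$. The operator $\Box=\Delta_y-\Delta_z$ has no fundamental solution of order at most $(n-4)/2$.
\end{proposition}

\begin{proof}
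Put $s=(n-4)/2>0$ and $\tau=|y|^2/|z|^2$. For $z\neq0$, define
$$
h(y,z)=\log|z|^2+\int_1^\tau\frac{1-(1-w)_+^s}{w}\,dw .
$$
We have $h=\log|y|^2$ for $\tau\geq1$, and we use this formula to extend $h$ to $\reals^n\setminus\{0\}$. The integrand is smooth at $w=0$, so $h$ is smooth off the cone $\{|y|=|z|\}$. For $0<\tau<1$,
$$
h=\log|y|^2+G(\tau),\qquad G(\tau)=\int_\tau^1(1-w)^s\frac{dw}{w}.
$$
Near any non-zero point of the cone, $h$ is therefore the sum of a smooth function and a smooth multiple of $(1-\tau)_+^{s+1}$, and $d\tau\neq0$ there. In particular, $h$ is continuous on $\reals^n\setminus\{0\}$ and belongs to $W^{2,1}_{\loc}(\reals^n\setminus\{0\})$.

We claim that $\Box h=0$. The function $\log|y|^2$ is harmonic for $y\neq0$. With $\gamma(\tau)=\tau G'(\tau)=-(1-\tau)^s$, we have, for $0<\tau<1$,
$$
\Delta_yG(\tau)=\frac{4}{|z|^2}\,\gamma',\qquad\Delta_zG(\tau)=\frac{4}{|z|^2}\,(\tau\gamma'-s\gamma),
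$$
and $(1-\tau)\gamma'+s\gamma=0$. Hence, $\Box h=0$ almost everywhere, and thus in $\DD'(\reals^n\setminus\{0\})$. Moreover, $h(rx)=h(x)+2\log r$ for $r>0$. It follows that $h(x)=2\log|x|+O(1)$ is locally integrable on $\reals^n$, and that $\Box h$ is a homogeneous distribution of degree $-2>-n$ supported at the origin. This proves the claim.

Consequently,
\begin{equation}\label{eq:f}
f=\Box(\chi h)=h\,\Box\chi+2\nabla_y\chi\cdot\nabla_yh-2\nabla_z\chi\cdot\nabla_zh
\end{equation}
is supported in $\{1\leq|x|\leq2\}$. It is smooth off the cone, and near the cone it is the sum of a smooth function and a smooth multiple of $(1-\tau)_+^s$. Thus, $f\in C^s$ if $n$ is odd and $f\in W^{s,\infty}$ if $n$ is even. Let $\phi_\varepsilon$, $0<\varepsilon<1$, be a standard mollifier and put $u_\varepsilon=(\chi h)*\phi_\varepsilon$. In both cases, $\Box u_\varepsilon=f*\phi_\varepsilon$ is bounded in $C^s$, whereas $u_\varepsilon(0)=2\log\varepsilon+O(1)$.
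\end{proof}

\begin{proposition}\label{p:schrodinger}
Let $n\in\{3,4\}$ and write $x=(y,t)\in\reals^{n-1}\times\reals$. The operator $\mathcal L=\partial_t-i\Delta_y$ has no fundamental solution of order at most $(n-3)/4$.
\end{proposition}

\begin{proof}
Put $d=n-1$. For $0<\sigma\leq1$, let
$$
w_\sigma(y,t)=(\sigma/z)^{d/2}e^{-|y|^2/(4z)},\qquad z=\sigma+it .
$$
Then $\mathcal Lw_\sigma=0$ and $w_\sigma(0)=1$. The function
$$
f_\sigma=\mathcal L(\chi w_\sigma)=w_\sigma\,\mathcal L\chi-2i\nabla_y\chi\cdot\nabla_yw_\sigma
$$
is supported in $\{1\leq|x|\leq2\}$. Set $r=\sigma^{1/2}/|z|$. On this shell, $|z|\leq3$, and either $|y|\geq1/2$ or $|t|\geq1/2$; in the latter case $r\leq2$. Therefore,
$$
|e^{-|y|^2/(4z)}|=e^{-r^2|y|^2/4}\leq Ce^{-r^2/16}.
$$
Each $y$-derivative of $w_\sigma$ costs a factor $O(|z|^{-1})$ and each $t$-derivative a factor $O(|z|^{-2})$. Hence,
$$
|f_\sigma|+|z|^2|\nabla f_\sigma|\leq C\sigma^{d/2}|z|^{-d/2-1}e^{-r^2/16}=C\sigma^{(n-3)/4}r^{d/2+1}e^{-r^2/16}.
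$$
Since $\sigma=r^2|z|^2$ and $d/2+1\geq2$, we arrive at
\begin{equation}\label{eq:fsigma}
|f_\sigma|+\sigma|\nabla f_\sigma|\leq C\sigma^{(n-3)/4}\min\{r^2,r^{-2}\}.
\end{equation}

Let $u_J=\sum_{j=1}^J\chi w_{2^{-j}}$, so that $u_J(0)=J$. If $n=3$, we use
$$
\min\{r^2,r^{-2}\}\leq\sigma+\min\{\sigma/t^2,t^2/\sigma\}.
$$
The sum of the right-hand side over $\sigma=2^{-j}$, $j\geq1$, is bounded uniformly in $t$. Hence, $\mathcal Lu_J$ is bounded in $C^0$. If $n=4$, then \eqref{eq:fsigma} gives $|f_\sigma|\leq C\sigma^{1/4}$ and
$$
|f_\sigma(x)-f_\sigma(x')|\leq C\sigma^{1/4}\min\{1,|x-x'|/\sigma\}.
$$
Summing over $\sigma=2^{-j}$, we see that $\mathcal Lu_J$ is bounded in $C^{1/4}$.
\end{proof}

This completes the proof of Theorem \ref{t:main}.

\begin{proof}[Proof of Corollary \ref{c:structure}]
The number $k=k_n$ is the least integer greater than $s_n$. A sum of derivatives of order at most $k-1$ of Radon measures has order at most $k-1\leq s_n$, so the second assertion follows from Theorem \ref{t:main}(2).

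For the first one, let $E$ be as in Theorem \ref{t:main}(1) and choose $s_n<s<k$. Let $\phi\in\DD(\reals^n)$. For each $\omega\in\DD(\reals^n)$ and $R\geq1$, we have $\norm{\omega(-D/R)\varphi}_{C^s}\leq CR^s\norm{\varphi}_\infty$. By duality, $\norm{\omega(D/R)(\phi E)}_1\leq CR^s$. As $\chi_2$ vanishes near the origin, there are $\omega_\alpha\in\DD(\reals^n)$ such that $\chi_R(\xi)=\sum_{|\alpha|=k}(\xi/R)^\alpha\omega_\alpha(\xi/R)$ for all $R=2,4,\ldots$. Thus,
$$
\phi E=\chi_1(D)(\phi E)+\sum_{|\alpha|=k}D^\alpha\sum_{R=2,4,\ldots}R^{-k}\omega_\alpha(D/R)(\phi E),
$$
where the first term is integrable and the inner series converge in $L^1$. We multiply by a cut-off function equal to $1$ near $\operatorname{supp}\phi$ and use the Leibniz rule. This expresses $\phi E$ as a sum of derivatives of order at most $k$ of integrable functions supported within distance one of $\operatorname{supp}\phi$. It remains to sum over a locally finite partition of unity.
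\end{proof}

\section{The Sobolev regularity of fundamental solutions}\label{s:sobolev}

We end with the counterpart of Theorem \ref{t:main} for the Bessel potential spaces $H^{s,p}$; see \cite{Triebel} for their standard properties. The exponent $s_n(p)$ was defined in \eqref{eq:snp}. Some assumption on $P$ is needed here, since the operator $P=1$ has the fundamental solution $\delta$, which belongs to $H^{-s,2}$ only if $s>n/2$.

\begin{theorem}\label{t:sobolev}
Let $n\geq4$ and $1<p\leq2$. If $P$ is a complete polynomial on $\reals^n$, then $P(D)$ has a fundamental solution that belongs to $H^{-s,p}_{\loc}(\reals^n)$ for all $s>s_n(p)$. There is a complete polynomial $P$ of degree two such that no fundamental solution of $P(D)$ belongs to $H^{-s,p}_{\loc}(\reals^n)$ for any $s<s_n(p)$.
\end{theorem}

\begin{proof}
Let $p'$ be the conjugate exponent and $s>s_n(p)$. We argue as in \eqref{eq:sum}, now pairing $L^p$ with $L^{p'}$ and using $\norm{\omega(D/R)\varphi}_{p'}\leq CR^{-s}\norm{\varphi}_{H^{s,p'}}$. Proposition \ref{p:dyadic} shows that $\{\check m_\zeta:\zeta\in Z\}$ is bounded in $H^{-s,p}$. Hence, the fundamental solution \eqref{eq:E} belongs to $H^{-s,p}_{\loc}$.

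For the second assertion, we use the operators from Subsection \ref{ss:examples}, whose polynomials are complete. As $s_n(p)>0$, we may assume that $0\leq s<s_n(p)$. By \eqref{eq:reproduce}, a fundamental solution in $H^{-s,p}_{\loc}$ would give
\begin{equation}\label{eq:apriori}
|u(0)|\leq C\norm{P(D)u}_{H^{s,p'}}
\end{equation}
for all test functions $u$ supported in a fixed ball.

Let $n\geq5$. The function $(x_1)_+^{s_n}$ belongs to $H^{s,p'}_{\loc}$, because $s<s_n(p)=s_n+1/p'$. Taking $1-\tau$ as a local coordinate near the cone, we see that the function $f$ in \eqref{eq:f} belongs to $H^{s,p'}$. The functions $u_\varepsilon$ from the proof of Proposition \ref{p:ultra} therefore violate \eqref{eq:apriori}.

Let $n=4$. Since $\min\{r^2,r^{-2}\}\leq\min\{1,\sigma/t^2\}$, the estimate \eqref{eq:fsigma} yields
$$
\norm{f_\sigma}_{p'}+\sigma\norm{\nabla f_\sigma}_{p'}\leq C\sigma^{1/4+1/(2p')}=C\sigma^{s_4(p)}.
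$$
As $0\leq s<1$, interpolation gives $\norm{f_\sigma}_{H^{s,p'}}\leq C\sigma^{s_4(p)-s}$, which tends to $0$ as $\sigma\to0^+$. Since $(\chi w_\sigma)(0)=1$, this again contradicts \eqref{eq:apriori}.
\end{proof}

\end{document}
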